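\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\A}{\mathfrak A}
\newcommand{\DD}{\mathfrak D}
\newcommand{\hil}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}

\begin{document}
\title{Scattering of anyons in two-dimensional\\ quantum spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
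\maketitle

\begin{abstract}
We construct scattering states of any number of abelian or non-abelian anyons in
gapped quantum spin systems and prove that they carry a braided Fock structure. We
also show that at large impact parameters the $S$-matrix converges to the braid
operator of the world lines. The results are unconditional for Kitaev's quantum
double model of any finite group with any weak, translation invariant, finite-range
perturbation. The perturbation need not conserve the number of anyons. Elsewhere in
the same phase they hold for every isolated mass shell. The proof is of Haag--Ruelle
type. Each particle is written as a cloud acting on a bare anyon, the radius of the
cloud is cut off in a time-dependent way, and time and cut-off are varied separately.
\end{abstract}

\section{Introduction and results}

The mathematical theory of anyons in quantum spin systems has matured considerably
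since Kitaev introduced the quantum double models \cite{Ki03}. Superselection
sectors, fusion rules and braiding have been derived from the ground state
\cite{Na11,Og22,BV25}, and their stability under perturbations has been studied in
detail \cite{BHM10,CNN20}. This theory describes anyons which are held in place or
moved by hand. A generic perturbation, such as a magnetic field, sets them in motion,
and physicists then treat them as particles with a dispersion relation \cite{VDS09}.
Two questions arise. Does the microscopic time evolution have states in which several
such particles fly apart? How does their statistics show up in a collision? We answer
both in this paper.

In relativistic quantum field theory, Haag--Ruelle theory \cite{Ha58,Ru62} was
extended to braid statistics in \cite{FM91,FGR96}, and Bros and Mund showed that such
statistics forces non-trivial scattering \cite{BM12}. These results are axiomatic. For
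spin systems, scattering states were constructed by Yarotsky near product states
\cite{Ya04} and by Bachmann, Dybalski and Naaijkens in general gapped systems
\cite{BDN16}. Their particles are created from the ground state by almost local
observables, which excludes anyons. Barata and Nill constructed the charged sectors of
the $\Z_N$ Higgs model, and a connection between them, as preparation for a scattering
theory \cite{BN98}. The closest result is due to Bachmann, Nachtergaele and Vadnerkar
\cite{BNV23}. They add to the abelian quantum double models special hopping terms which
conserve the number of anyons, and analyze the resulting two-body problem. To our
knowledge, scattering states have not been constructed for anyons in a spin system
without such a conservation law, or for non-abelian anyons in any spin system.

Our method comes from the work of Dybalski and Pizzo on two electrons in the massless
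Nelson model \cite{DP14}, which builds on \cite{Al73} and on unpublished notes of
J.~Fr\"ohlich. In that work a physical particle is a cloud acting on a bare particle,
and two particles are multiplied by letting both clouds act on a bare pair. The clouds
carry an infrared cut-off which is removed as $t\to\infty$. Changes of time are
controlled by Cook's method and changes of the cut-off by scalar products.

Let us explain informally how this applies to anyons. The bare particle is an anyon
$\xi_x$ pinned at a site $x$. A freely moving wave packet of velocity about $w$ has,
up to a small error, the form
\begin{equation}
e^{-itH}\psi\approx A_t\,\xi_{x(t)},\qquad x(t)\approx tw,
\end{equation}
where $A_t$ is an observable supported within a distance $r_t\ll t$ of $x(t)$. The
radius $r_t$ takes the place of the inverse infrared cut-off. No local operator creates
a bare anyon. However, the states with $n$ bare anyons at given distant sites form a
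Hilbert space, the fusion space, and these spaces form a flat bundle over the
configuration space. For a parallel section $\nu$ we consider
\begin{equation}\label{intro}
\Psi_t=e^{itH}A_{1,t}\cdots A_{n,t}\,\nu_{x_1(t),\dots,x_n(t)} .
\end{equation}
We have no useful bound on $\|A_{i,t}\|$, and none is needed. As long as the clouds do
not overlap, local topological order makes the product in \eqref{intro} an exact
isometry. This is why the cut-off is imposed, and it replaces the clustering estimates
of Haag--Ruelle theory. The error estimates are uniform enough to follow \eqref{intro}
from $t=-\infty$ to $t=+\infty$ when the world lines stay far apart. This yields the
asymptotics of the $S$-matrix.

Three limitations should be stated. We do not prove asymptotic completeness. Away from
weak coupling the existence of a mass shell is an assumption, as in \cite{BDN16}. Our
hypotheses describe phases with a commuting projector representative, and we verify
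them only for the quantum doubles.

The rest of this section contains the setting and the results. Section~\ref{s:main}
derives the scattering theorems from one proposition on the approximants.
Sections~\ref{s:prod} and \ref{s:phase} prove this proposition. The appendices
construct the Hamiltonians and treat the quantum double models.

\subsection{The model}

Let $\A$ be the quasi-local algebra of a spin system on $\Z^2$ with finite-dimensional
sites, and let $\theta_x$ be the translations. We write $p_x=\theta_x(p)$,
$h_x=\theta_x(h)$, and so on. Let $|\cdot|$ be the maximum norm,
$\La_r(x)=\{y\in\Z^2:|y-x|\le r\}$ and $\La_r=\La_r(0)$. The algebra $\A_\infty$ of
almost local observables is defined by finiteness of the norms
\[
\|A\|_N=\|A\|+\sup_{r\ge1}r^N\|A-\mathbb E_rA\|,\qquad N\in\mathbb N,
\]
where $\mathbb E_r$ is the tracial conditional expectation onto $\A(\La_r)$.

The anyon types are described by a finite set of labels $a$, including the vacuum label
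$0$, and by projections $q^a\in\A(\La_s)$ for some integer $s\ge1$. We set $p=q^0$ and
assume:
\begin{itemize}
\item[(T1)] Each $q^a$ commutes with $p_y$ for $y\ne0$. The projections
$P^a_r=q^a\prod_{0<|y|\le r}p_y$ are non-zero, and there are states $\om_a$ such that
\begin{equation}\label{ltqo}
P^a_{r+s}\,A\,P^a_{r+s}=\om_a(A)\,P^a_{r+s},\qquad A\in\A(\La_r),\quad r\ge0 .
\end{equation}
\item[(T2)] The GNS representations $(\pi_a,\hil_a,\xi_a)$ of the $\om_a$ are pairwise
inequivalent. In each of them the translations are implemented by a unitary
representation $U_a$ of $\Z^2$.
\end{itemize}
For $a=0$, \eqref{ltqo} is the local topological order condition of \cite{BHM10}. By
\eqref{ltqo}, $\om_a$ is the only state giving the value one to all $P^a_r$, so it is
pure. The vector $\xi_{a,x}=U_a(x)\xi_a$ is a bare anyon at $x$. We say that a vector
$\eta$ has a \emph{defect} at $y$ if $p_y\eta\neq\eta$.

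The dynamics is a strongly continuous group of automorphisms $\tau_t$ commuting with
translations. We assume:
\begin{itemize}
\item[(D1)] For each $N$ there are $C,M$ with
$\|\tau_t(A)\|_N\le C(1+|t|)^M\|A\|_M$. On $\A_\infty$ the generator of $\tau_t$ is
$A\mapsto i\sum_y[h_y,A]$ for some $h=h^*\in\A_\infty$.
\item[(D2)] $\pi_0(h)\xi_0=0$.
\end{itemize}
These conditions hold, after a quasi-local change of variables, for every translation
invariant finite-range Hamiltonian with a gapped ground state in the phase of $\om_0$
(Lemma~\ref{l:filter}). They do not require $h$ to commute with the $p_y$.

A \emph{finite-defect representation} is the GNS representation of a state whose cyclic
vector has finitely many defects. In any such representation $\sum_yh_y$ defines a
self-adjoint Hamiltonian $H$ which implements $\tau_t$ (Lemma~\ref{l:domain}). In
$\pi_a$ we call it $H_a$. It commutes with $U_a$.

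Our main example is the quantum double model of a finite group $G$. Every edge of the
square lattice carries $\ell^2(G)$, and the site $x$ consists of the two edges pointing
right and up from $x$. Let $\sA^g_x$ be the gauge transformation by $g$ at the vertex
$x$. The face $x$ is the one with lower left corner $x$. Let $\sB^\varphi_x$ project
onto configurations whose counterclockwise holonomy around this face, based at $x$,
equals $\varphi$. Put
\[
\sA_x=|G|^{-1}\sum_g\sA_x^g,\qquad \sB_x=\sB_x^1,\qquad p_x=\sA_x\sB_x .
\]
The operators $\sB_0^\varphi\sA_0^g$ span a copy $\DD$ of the Drinfeld double of $G$.
Its simple summands are labelled by a conjugacy class $[\varphi]$ and an irreducible
representation of the centralizer $Z_\varphi$. In each summand we choose a minimal
projection $q^a=\sB_0^\varphi f$, where $f$ is a minimal projection in the span of the
$\sA^g_0$, $g\in Z_\varphi$. The label is a \emph{pure charge} if $\varphi=1$, and a
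\emph{pure flux} if the representation of $Z_\varphi$ is trivial.

\begin{proposition}\label{p:double}
These data satisfy {\rm(T1)} and {\rm(T2)}. The vectors in $\hil_a$ without defects
outside the origin form the finite-dimensional space $\DD\xi_a$. For any labels $a_i$
and distinct sites $x_i$ there is a state with $q^{a_i}_{x_i}=1$ for all $i$ and
$p_y=1$ at all other sites.
\end{proposition}

This is close to known results, cf.\ \cite{Ki03,BV25}. Appendix~\ref{a:double} gives a
short proof of the form we need.

\subsection{Spectral theory}

Write $U_a(x)=e^{-iK\cdot x}$. A \emph{mass shell} of type $a\neq0$ is the graph of a
smooth function $\varepsilon$, defined on an open subset of $\T^2$, which is a
relatively open subset of the joint spectrum of $(H_a,K)$. The single-particle space
$\K_a\subset\hil_a$ is the spectral subspace of the union of all mass shells. It
carries the velocity operator, which equals $\nabla\varepsilon(K)$ on each shell.

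For the quantum double we consider the Hamiltonians
\begin{equation}\label{Hla}
H(\la)=\sum_y(h^0_y+\la v_y),\qquad h^0=2-\sA_0-\sB_0\quad\text{or}\quad h^0=1-p,
\end{equation}
where $v$ is an arbitrary self-adjoint local observable. The first choice of $h^0$ is
Kitaev's. For $a\ne0$ let $\E_a=\{\eta\in\DD\xi_a:h^0\eta=\eta\}$. With the first
choice this space is non-zero for all pure charges and pure fluxes. With the second it
is non-zero for all $a\neq0$.

\begin{theorem}\label{t:spec}
There is $\la_0>0$ such that the following holds for $|\la|\le\la_0$.
\begin{itemize}
\item[(a)] There is an automorphism $\alpha_\la$, commuting with translations, such
that $\om_0\circ\alpha_\la$ is a gapped ground state of \eqref{Hla}. If $\tau^\la_t$
is the dynamics of \eqref{Hla}, then $\tau_t=\alpha_\la\tau_t^\la\alpha_\la^{-1}$
satisfies {\rm(D1)} and {\rm(D2)}.
\item[(b)] Let $\E_a\ne0$. The part of $(H_a,K)$ with energy in $[\frac12,\frac32]$ is
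unitarily equivalent to multiplication by $(m_a(\ka),\ka)$ on $L^2(\T^2;\E_a)$, where
$m_a$ is a smooth Hermitian matrix function. Its eigenvalues form mass shells over an
open dense subset of $\T^2$, and over all of $\T^2$ if $\dim\E_a=1$.
\item[(c)] For $x\neq0$ and $\eta,\eta'\in\E_a$,
\[
\int\frac{d\ka}{(2\pi)^2}\,e^{i\ka\cdot x}\lan\eta',m_a(\ka)\eta\ran
=\la\sum_y\lan U_a(x)\eta',v_y\eta\ran+O(\la^2).
\]
If the matrix given by the sum has non-zero trace for some $x\ne0$, then for small
$\la\ne0$ the velocity is non-constant on some mass shell of type $a$.
\end{itemize}
\end{theorem}

The proof is in Appendix~\ref{a:spec}. Statements about $\tau_t$ in a representation
$\pi$ are statements about \eqref{Hla} in the representation $\pi\circ\alpha_\la$. The
trace in (c) is a linear functional of $v$. It is non-zero for the hopping operators of
Appendix~\ref{a:double}, and hence for generic $v$ of sufficient range.

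\subsection{Scattering theory}\label{s:scatt}

Fix a finite-defect representation $\pi$ on $\hil$ and an integer $n\ge2$. For a
configuration $x=(x_1,\dots,x_n)$ put $d(x)=\min_{i\ne j}|x_i-x_j|$. For non-zero
labels $a=(a_1,\dots,a_n)$ and a lattice configuration with $d(x)\ge D:=100s$, the
\emph{fusion space} is
\[
\V_{a,x}=\{\nu\in\hil:\ q^{a_i}_{x_i}\nu=\nu\ \text{for all }i,\quad
p_y\nu=\nu\ \text{for } y\notin\{x_1,\dots,x_n\}\}.
\]
For the quantum double, Proposition~\ref{p:double} provides a representation in which
it is non-zero. A single anyon at $y$ with a cloud of radius $r$ is a vector in
\[
\hil_b(y,r)=\A(\La_r(y))\,\xi_{b,y}\subset\hil_b .
\]
We denote the orthogonal projection onto this space by $\Pi_{y,r}$. Dressed anyons are
multiplied by the map
\begin{equation}\label{J}
J_x\big(A_1\xi_{a_1,x_1}\otimes\dots\otimes A_n\xi_{a_n,x_n}\otimes\nu\big)
=A_1\cdots A_n\nu,\qquad A_i\in\A(\La_{d(x)/4}(x_i)),
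\end{equation}
where $\nu\in\V_{a,x}$. For $|x'-x|\le d(x)/10$ we define the parallel transport
\begin{equation}\label{T}
T_{x'x}\nu=J_x(\xi_{a_1,x_1'}\otimes\dots\otimes\xi_{a_n,x_n'}\otimes\nu).
\end{equation}
By Lemma~\ref{l:J}, $J_x$ is a well-defined isometry, $T_{x'x}$ maps $\V_{a,x}$ into
$\V_{a,x'}$, and $T_{x''x'}T_{x'x}=T_{x''x}$ whenever all three maps are defined.

Let $C_n=\{w\in(\R^2)^n:d(w)>0\}$ and let $[\,\cdot\,]$ denote the integer part. For
$w\in C_n$, the maps $T$ identify the spaces $\V_{a,[\ell w]}$ for all large $\ell$
with a single space $\V_a(w)$. They also identify the spaces $\V_a(w')$ consistently
over the box $|w'-w|\le d(w)/30$. Thus $\V_a$ is a flat Hilbert bundle over $C_n$.
Permuting labels and positions together does not change $\V_{a,x}$, so the holonomy is
a unitary representation of a coloured braid group. This representation is the
statistics of the anyons, as defined by hopping operators in \cite{BN98,LW03}.

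The asymptotic Hilbert spaces are the ones familiar from \cite{MS93,FGR96}. Decompose
$\K_b=\int^\oplus d\mu(w)\,\K_b(w)$ with respect to the velocity. Let
$\mathcal F_n^\pm$ be the space of permutation invariant sections of
\[
C_n\ni w\mapsto\bigoplus_a\K_{a_1}(w_1)\otimes\dots\otimes\K_{a_n}(w_n)\otimes\V_a(\pm w)
\]
which are square-integrable for $\mu^{\otimes n}/n!$. The free Hamiltonian
$H_{\rm as}=\sum_iH_{a_i}$ acts on it.

A \emph{wave packet} of type $b$ is a vector $\psi=g(H_b,K)A\xi_b$, where $A$ is local
and the support of $g\in C_0^\infty(\R\times\T^2)$ meets the spectrum only in one mass
shell. Its velocity support is $V(\psi)=\nabla\varepsilon(\operatorname{supp}f)$, where
$f(\ka)=g(\varepsilon(\ka),\ka)$.

Let $w\in C_n$, let $\psi_i$ be wave packets of types $a_i$ with $V(\psi_i)$ within
distance $d(w)/100$ of $w_i$, and let $\nu\in\V_a(\pm w)$. We extend $\nu$ to a
parallel section near $\pm w$ and form the section
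$\psi_1\otimes\dots\otimes\psi_n\otimes\nu$. The sum of its $n!$ permutations is
denoted by $\psi_1\times\dots\times\psi_n\times\nu$. These \emph{elementary vectors}
span a dense subspace of $\mathcal F_n^\pm$. The corresponding approximants are
\begin{equation}\label{approx}
\Psi_t=e^{itH}J_{x(t)}\Big(\bigotimes_{i=1}^n\Pi_{x_i(t),r_t}\,e^{-itH_{a_i}}\psi_i
\otimes\nu_{x(t)}\Big),\qquad x(t)=[tw],\quad r_t=\frac{d(w)|t|}{25}.
\end{equation}

\begin{theorem}\label{t:main}
Assume {\rm(T1), (T2), (D1), (D2)}.
\begin{itemize}
\item[(a)] The limits $\Psi^\pm=\lim_{t\to\pm\infty}\Psi_t$ exist, and
$\|\Psi_t-\Psi^\pm\|=O(|t|^{-\infty})$.
\item[(b)] The maps $\psi_1\times\dots\times\psi_n\times\nu\mapsto\Psi^\pm$ extend to
isometries $W^\pm_n:\mathcal F_n^\pm\to\hil$ with
$e^{-itH}W_n^\pm=W_n^\pm e^{-itH_{\rm as}}$. For a fixed sign, their ranges are
orthogonal for different $n$.
\item[(c)] Uniformly in $A_i\in\A(\La_{r_t}(x_i(t)))$ with $\|A_i\|\le1$, as
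$t\to\pm\infty$,
\[
\lan\Psi^\pm,\tau_t(A_1\cdots A_n)\Psi^\pm\ran
=\|\nu\|^2\prod_i\lan\psi_i,\tau_t(A_i)\psi_i\ran+O(|t|^{-\infty}).
\]
\end{itemize}
\end{theorem}

The $n$-particle $S$-matrix is $S=(W_n^+)^*W_n^-$. To describe it at large impact
parameters, let $b\in(\Z^2)^n$ and $w\in C_n$ be such that the lines $b_i+tw_i$ never
collide. Then $d(b+tw)\ge d_0(1+|t|)$ for some $d_0>0$ and all $t\in\R$. The path
$t\mapsto(b+tw)/(1+|t|)$ joins $-w$ to $w$ in $C_n$. Let
$\mathcal T_b:\V_a(-w)\to\V_a(w)$ be the parallel transport along it.

\begin{theorem}\label{t:braid}
Let $V(\psi_i)$ lie within distance $d_0/100$ of $w_i$, and let $\nu\in\V_a(-w)$. For
$\ell\in\mathbb N$ put $\psi_i^\ell=U_{a_i}(\ell b_i)\psi_i$. Then, as $\ell\to\infty$,
\[
\big\|W_n^-(\psi_1^\ell\times\dots\times\psi_n^\ell\times\nu)
-W_n^+(\psi_1^\ell\times\dots\times\psi_n^\ell\times\mathcal T_b\nu)\big\|
=O(\ell^{-\infty}).
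\]
\end{theorem}

Distant anyons therefore keep their momenta, and $S$ acts on the fusion space by the
braid of their world lines. No adiabatic limit is involved, since the velocities are
fixed. By Proposition~\ref{p:double} and Theorem~\ref{t:spec}, both theorems apply to
\eqref{Hla} for every $G$, every $v$ and small $\la$.

\begin{corollary}\label{c:toric}
Let $G=\Z_2$ and let $v$ be a magnetic field with non-zero $x$- and $z$-components. For
small $\la\neq0$ the charge $e$ and the flux $m$ have non-constant velocities. For
their collision in the sector $\pi_{em}$ one has $\mathcal T_{-b}=-\mathcal T_b$. In
particular $S$ does not intertwine the translations of the individual particles, so
the scattering is non-trivial.
\end{corollary}

\noindent{\bf Standing assumptions and conventions.}
\begin{enumerate}
\item Conditions (T1), (T2), (D1), (D2) hold throughout Sections~\ref{s:main} to
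\ref{s:phase}. The symbols of representations are omitted.
\item Condition (T1) persists when $s$ is increased. We take $s$ so large that
Lemma~\ref{l:hop} holds.
\item $O(r^{-\infty})$ denotes a quantity bounded in norm by $C_Nr^{-N}$ for every $N$.
The constants may depend on the model, on $n$, on the wave packets and on the number
$\epsilon$ in \eqref{adm}. They do not depend on $t,x,y,r,\ell$. We assume
$\|\nu\|\le1$.
\end{enumerate}

\section{Main ingredients of the proof}\label{s:main}

Following \cite{DP14}, we treat time and cut-off as independent parameters. Fix wave
packets $\psi_i$ and $\epsilon>0$. For $y\in(\Z^2)^n$ put
$\psi_{i,t}=e^{-itH_{a_i}}U_{a_i}(y_i)\psi_i$. We call a cut-off $(x,r)$
\emph{admissible at time $t$} if
\begin{equation}\label{adm}
\epsilon|t|+D\le r\le d(x)/20,\qquad
y_i+tV(\psi_i)\subset x_i+[-r/2,r/2]^2\quad\text{for all }i .
\end{equation}
For $\nu\in\V_{a,x}$ we define
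\[
\Psi_t(x,r,\nu)=e^{itH}J_x\big(\Pi_{x_1,r}\psi_{1,t}\otimes\dots\otimes
\Pi_{x_n,r}\psi_{n,t}\otimes\nu\big).
\]
The following proposition is proved in Section~\ref{s:phase}.

\begin{proposition}\label{p:key}
If $(x,r)$ and $(x',r')$ are admissible at time $t$, then $T_{x'x}$ is defined and
\begin{align}
(1-\Pi_{x_i,r})\psi_{i,t}&=O(r^{-\infty}),\label{k0}\\
\partial_t\Psi_t(x,r,\nu)&=O(r^{-\infty}),\label{k1}\\
\Psi_t(x,r,\nu)-\Psi_t(x',r',T_{x'x}\nu)&=O(\min(r,r')^{-\infty}).\label{k2}
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:main}]
(a) Take $y=0$ and $\epsilon=d(w)/50$. For large $|t|$ the cut-off $(x(t),r_t)$ is
admissible at all times in $[t-1,t+1]$. To pass from $t$ to a time $t'$ in this
interval, we first change the time by \eqref{k1} and then the cut-off by \eqref{k2}.
This gives $\Psi_{t'}-\Psi_t=O(|t|^{-\infty})$, and (a) follows by summation.

By \eqref{k2}, every other admissible family of cut-offs gives the same limit, provided
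$\nu$ is transported by $T$. In particular the limit does not depend on the choice of
the centre $w$. It is multilinear, and by \eqref{J} it is unchanged when the particles
are relabelled.

(b) Consider two elementary vectors with the same sign and with $n$ and $n'$ particles.
We must show that their limits have the same scalar product as the vectors themselves.
Choose $\delta>0$ such that, in each of the two vectors, the velocity supports are more
than $2000\delta$ apart. By a smooth partition of unity in momentum, we may assume that
all velocity supports have diameter at most $\delta$. We choose the centres $w_i$ and
$w'_j$ in these supports. There are two cases.

Suppose first that some centre of one vector is more than $10\delta$ away from all
centres of the other. Say this is $w_i$. The two sections have disjoint supports and
are orthogonal. For both approximants we use the radius $r=3\delta|t|$, which is
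admissible with $\epsilon=2\delta$. For large $|t|$ the vector $e^{-itH}\Psi_t'$ has no
defects in $\La_{r+s}(x_i(t))$. Lemma~\ref{l:orth}, with the vacuum label, gives
$\lan\Psi_t,\Psi_t'\ran=0$.

Otherwise $n=n'$, and after relabelling $|w_i-w_i'|\le10\delta$ for all $i$. We can
then use the centre $w$ and the same cut-offs for both vectors. If $a_i\ne a_i'$ for
some $i$, the sections are orthogonal, and so are the approximants by
Lemma~\ref{l:orth}. If $a=a'$, the isometry of $J_x$ and \eqref{k0} give
\[
\lan\Psi_t,\Psi_t'\ran\longrightarrow\lan\nu,\nu'\ran\prod_i\lan\psi_i,\psi_i'\ran ,
\]
which is the scalar product of the sections. This proves isometry and orthogonality.

For fixed $u\in\R$, the vector $e^{-iuH}\Psi_{t+u}$ is an approximant at time $t$ for
the packets $e^{-iuH_{a_i}}\psi_i$. Its cut-off is admissible for large $|t|$. This
gives the intertwining relation.

(c) By (a) we may replace $\Psi^\pm$ by $\Psi_t$. By \eqref{J}, the operator $A_i$
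passes through $J_{x(t)}$ and acts on the $i$-th factor. Now use the isometry of
$J_{x(t)}$ and \eqref{k0}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:braid}]
Take $y=\ell b$, $\epsilon=d_0/50$ and
\[
x(t)=[\ell b+tw],\qquad r_t=d_0(\ell+|t|)/25 .
\]
We have $d(\ell b+tw)\ge d_0(\ell+|t|)$. So, for large $\ell$ and \emph{every}
$t\in\R$, this cut-off is admissible at all times in $[t-1,t+1]$. Let $\nu_t$ be
parallel along $x(t)$ and equal to $\nu$ at $t=-\infty$. The path $\ell b+tw$ is a
dilation of the one defining $\mathcal T_b$, so $\nu_t$ equals $\mathcal T_b\nu$ at
$t=+\infty$.

As above, $\Psi_t(x(t),r_t,\nu_t)$ changes by $O((\ell+|t|)^{-\infty})$ over a unit time
interval. Its limits at $t=\pm\infty$ therefore differ by $O(\ell^{-\infty})$. For fixed
$\ell$, \eqref{k2} identifies these limits with the two scattering states in the
theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:toric}]
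The Pauli matrix $\sigma^z$ on an edge moves $e$ along that edge, and $\sigma^x$ moves
$m$ across it. So Theorem~\ref{t:spec}(c) applies to both, and products of these
matrices applied to $\xi_{em}$ show that the fusion spaces are non-zero.

Along an edge, $\sigma^z\xi_{e,x}$ equals $\xi_{e,x'}$ up to a phase which depends only
on $x'-x$. These phases cancel on closed loops. Hence transporting $e$ once around $m$
is given by the product of $\sigma^z$ along the loop. This is the product of
$2\sB_y-1$ over the enclosed faces, which equals $-1$. The paths defining
$\mathcal T_b$ and $\mathcal T_{-b}$ differ by one such winding, so
$\mathcal T_{-b}=-\mathcal T_b$.

If $S$ intertwined the individual translations, Theorem~\ref{t:braid} would give
$S(\psi_1\times\psi_2\times\nu)=\psi_1\times\psi_2\times\mathcal T_{\pm b}\nu$ for both
signs. This is impossible for non-zero vectors.
\end{proof}

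\section{Products of dressed anyons}\label{s:prod}

This section contains the algebraic part of the argument. Its source is \eqref{ltqo}: a
linear relation between local operators which holds on a single bare anyon also holds
when other anyons are present far away.

\begin{lemma}\label{l:hop}
If $s$ is large enough, then for every label $b$ and every unit lattice vector $e$
there is $u\in\A(\La_s)$ with $u\xi_b=\xi_{b,e}$. Consequently
\begin{equation}\label{incl}
\xi_{b,y'}\in\hil_b(y,|y-y'|+s),\qquad
\hil_b(y',r)\subset\hil_b(y,r+|y-y'|+s).
\end{equation}
\end{lemma}

\begin{proof}
Choose a local $A$ with $\lan\xi_{b,e},A\xi_b\ran\ne0$. For large $R$ the vector
$\theta_e(P^b_R)A\xi_b$ is invariant under $q^b_e$ and under all $p_y$, $y\ne e$. Since
$\pi_b$ is irreducible and these conditions determine the state, the vector is a
multiple of $\xi_{b,e}$. The multiple is $\lan\xi_{b,e},A\xi_b\ran\neq0$. This gives a
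local $u$. Products of translates of such operators along a lattice path give
\eqref{incl}.
\end{proof}

\begin{lemma}\label{l:J}
The map $J_x$ is a well-defined isometry, and $T_{x'x}\V_{a,x}\subset\V_{a,x'}$. If
$\Phi\in\bigotimes_i\hil_{a_i}(x_i',r)$, where $r\le d(x')/4$ and
$r+|x-x'|+s\le d(x)/4$, then
\begin{equation}\label{compat}
J_{x'}(\Phi\otimes T_{x'x}\nu)=J_x(\Phi\otimes\nu).
\end{equation}
Moreover $T_{x''x'}T_{x'x}=T_{x''x}$ whenever all three maps are defined.
\end{lemma}

\begin{proof}
Let $R=d(x)/4$ and $Q_i=\theta_{x_i}(P^{a_i}_{R+s})$. These projections are supported
in the disjoint boxes $\La_{R+2s}(x_i)$ and act as the identity on $\V_{a,x}$. For
$A_i\in\A(\La_R(x_i))$ and $\nu,\nu'\in\V_{a,x}$, condition \eqref{ltqo} gives
\[
\lan\nu,A_1\cdots A_n\nu'\ran=\Big\lan\nu,\prod_i(Q_iA_iQ_i)\,\nu'\Big\ran
=\lan\nu,\nu'\ran\prod_i\lan\xi_{a_i,x_i},A_i\xi_{a_i,x_i}\ran .
\]
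Hence \eqref{J} preserves scalar products. In particular it is well defined.

By \eqref{incl}, $\xi_{a_i,x_i'}=u_i\xi_{a_i,x_i}$ with
$u_i\in\A(\La_{|x-x'|+s}(x_i))$, and $T_{x'x}\nu=u_1\cdots u_n\nu$. Consider one of the
projections defining $\V_{a,x'}$. If its centre is within $|x-x'|+2s$ of some $x_i$, it
passes through $J_x$ and acts trivially on $\xi_{a_i,x_i'}$. Otherwise it is a $p_y$
which commutes with all $u_i$ and fixes $\nu$. Thus $T_{x'x}\nu\in\V_{a,x'}$.

For $\Phi=\bigotimes_iA_i\xi_{a_i,x_i'}$, both sides of \eqref{compat} equal
$\prod_i(A_iu_i)\nu$. The last claim is \eqref{compat} for
$\Phi=\bigotimes_i\xi_{a_i,x_i''}$ and $r=|x''-x'|+s$. Its hypothesis holds because
$d(x')\le\frac65d(x)$ and $s\le d(x)/100$.
\end{proof}

In the next two lemmas $D\le r\le d(x)/20$, and $\Psi=J_x(\Phi\otimes\nu)$ with
$\Phi\in\bigotimes_i\hil_{a_i}(x_i,r)$. All defects of $\Psi$ lie in
$\bigcup_i\La_{r+s}(x_i)$.

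\begin{lemma}\label{l:orth}
Let $b\ne a_i$, where $b=0$ is allowed. If $\theta_{x_i}(P^b_{r+s})\Psi'=\Psi'$ and
$A'\in\A(\La_r(x_i))$, then $\lan\Psi,A'\Psi'\ran=0$.
\end{lemma}

\begin{proof}
For $A\in\A(\La_r(x_i))$ consider
$\theta_{x_i}(P^b_{r+s})A'^*A\,\xi_{a_i,x_i}\in\hil_{a_i}$. It is invariant under
$q^b_{x_i}$ and all $p_y$, $y\ne x_i$. If it were non-zero, it would induce a translate
of $\om_b$, contrary to (T2). Passing the operator through $J_x$, we obtain
$\theta_{x_i}(P^b_{r+s})A'^*\Psi=0$.
\end{proof}

\begin{lemma}\label{l:ham}
Let $H^{(i)}=\sum_{y\in\La_{2r}(x_i)}\theta_y(\mathbb E_rh)\in\A(\La_{3r}(x_i))$. Then
\[
\Big(H-\sum_iH^{(i)}\Big)\Psi=O(r^{-\infty})\|\Psi\|,\qquad
(H_{a_i}-H^{(i)})\Pi_{x_i,r}=O(r^{-\infty}).
\]
Moreover $\|H_b\Pi_{y,R}\|\le CR^2$ for all $b$, $y$ and $R\ge D$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:domain}, $H\Psi=\sum_yh_y\Psi$. Replacing $h$ by $\mathbb E_rh$ in the
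$O(r^2)$ terms with $y\in\bigcup_i\La_{2r}(x_i)$ costs $O(r^{-\infty})$. For any other
$y$ put $\rho=\min_i|y-x_i|>2r$. The vector $\Psi$ has no defects in $\La_{\rho/3}(y)$,
so $\|h_y\Psi\|\le C_N\rho^{-N}\|\Psi\|$ by \eqref{vac}. Summation gives the first
bound. The same argument for a single anyon gives the second. The last bound follows
from the second one, because $\|H^{(i)}\|\le Cr^2$.
\end{proof}

\section{Non-stationary phase arguments}\label{s:phase}

We first show that the cloud of a particle decays rapidly. We then follow the particle
in time.

\begin{lemma}\label{l:cloud}
Let $g\in C_0^\infty(\R\times\T^2)$, let $A$ be local and let $\phi=g(H_b,K)A\xi_b$.
Then $(1-\Pi_{0,r})\phi=O(r^{-\infty})$.
\end{lemma}

\begin{proof}
With $\Gamma_t$ from Lemma~\ref{l:domain},
\[
\phi=\sum_y\int dt\;\hat g(t,y)\,U_b(y)\,\tau_t(A)\Gamma_t\,\xi_b ,
\]
where $\hat g$ decays rapidly. The terms with $|y|>r/3$ contribute $O(r^{-\infty})$.
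For the others, (D1) and \eqref{gamma} show that $U_b(y)\tau_t(A)\Gamma_t\xi_b$ lies
within $C(1+|t|)^Mr^{-N}$ of $\hil_b(y,r/3)$. For $r\ge 3s$ this space is contained in
$\hil_b(0,r)$ by \eqref{incl}.
\end{proof}

\begin{lemma}\label{l:packet}
Let $\psi$ be a wave packet of type $b$. If $r\ge\epsilon|t|+D$ and
$tV(\psi)\subset x+[-r/2,r/2]^2$, then $(1-\Pi_{x,r})e^{-itH_b}\psi=O(r^{-\infty})$.
\end{lemma}

\begin{proof}
Write $\psi=g(H_b,K)A\xi_b$. Choose $g_0\in C_0^\infty$ which equals one on the part of
the spectrum in $\operatorname{supp}g$, and whose support meets the spectrum only in
the same mass shell. With $\phi=g_0(H_b,K)A\xi_b$ we have
\[
e^{-itH_b}\psi=\sum_yf_t(y)U_b(y)\phi,\qquad
f_t(y)=\int\frac{d\ka}{(2\pi)^2}\,e^{i(\ka\cdot y-\varepsilon(\ka)t)}f(\ka).
\]
Let $|y-x|\ge3r/4$. On the support of $f$, the gradient of the phase has norm at least
$|y-x|/3$. Its higher derivatives are bounded by $C|t|\le C'|y-x|$. Integration by
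parts gives $|f_t(y)|\le C_N|y-x|^{-N}$, so these terms contribute $O(r^{-\infty})$.

There are $O(r^2)$ remaining terms, with bounded coefficients. In each of them
$U_b(y)\phi$ lies within $O(r^{-\infty})$ of $\hil_b(y,r/8)\subset\hil_b(x,r)$, by
Lemma~\ref{l:cloud} and \eqref{incl}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key}]
Estimate \eqref{k0} is Lemma~\ref{l:packet} translated by $y_i$. It also holds for the
wave packets $H_{a_i}\psi_i$.

To prove \eqref{k1}, put $\phi_i=\Pi_{x_i,r}\psi_{i,t}$. The operator $H^{(i)}$ passes
through $J_x$, so
\begin{align*}
-ie^{-itH}\partial_t\Psi_t(x,r,\nu)
={}&\Big(H-\sum_iH^{(i)}\Big)J_x(\phi_1\otimes\dots\otimes\phi_n\otimes\nu)\\
&+\sum_iJ_x\big(\phi_1\otimes\dots\otimes
(H^{(i)}\phi_i-\Pi_{x_i,r}H_{a_i}\psi_{i,t})\otimes\dots\otimes\nu\big).
\end{align*}
The first line is $O(r^{-\infty})$ by Lemma~\ref{l:ham}. In the second line we use the
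isometry of $J_x$ and the chain
\[
H^{(i)}\phi_i=\Pi_{x_i,3r}H^{(i)}\phi_i\approx\Pi_{x_i,3r}H_{a_i}\phi_i
\approx\Pi_{x_i,3r}H_{a_i}\psi_{i,t}\approx\Pi_{x_i,r}H_{a_i}\psi_{i,t},
\]
where $\approx$ means equality up to $O(r^{-\infty})$. The first approximation is
Lemma~\ref{l:ham}. The second uses $\|H_{a_i}\Pi_{x_i,3r}\|\le Cr^2$ and \eqref{k0}.
The third is \eqref{k0} for $H_{a_i}\psi_i$.

Finally we prove \eqref{k2}. Suppose that $r\le r'$. By \eqref{adm}, $|x-x'|\le r'$ and
$d(x)\ge d(x')-2r'\ge18r'$. Hence $T_{x'x}$ and $T_{xx'}$ are both defined and are
inverse to each other, so this assumption is no loss of generality. By \eqref{compat},
\[
\Psi_t(x',r',T_{x'x}\nu)=e^{itH}J_x\Big(\bigotimes_i\Pi_{x_i',r'}\psi_{i,t}\otimes\nu\Big).
\]
Both approximants are now images under the same isometry, and \eqref{k0} gives
\eqref{k2}.
\end{proof}

\appendix

\section{Domain questions}

Let $A\in\A_\infty$ satisfy $A\xi_0=0$, and put $A'=\mathbb E_{r-s}A$. By \eqref{ltqo},
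$\|A'P^0_r\|=\|A'\xi_0\|\le\|A-A'\|$. Therefore
\begin{equation}\label{vac}
\|AP^0_r\|\le C_N\|A\|_N(1+r)^{-N}.
\end{equation}
In particular, $\sum_yh_y$ converges on the space $\mathcal D$ of vectors with finitely
many defects, and it is symmetric there.

\begin{lemma}\label{l:domain}
In a finite-defect representation with cyclic vector $\xi$, the operator $\sum_yh_y$ is
essentially self-adjoint on $\mathcal D$. Its closure $H$ implements $\tau_t$. Moreover
$e^{itH}\xi=\Gamma_t\xi$ with unitaries $\Gamma_t\in\A$ such that, for every $N$ and
suitable $C,M$,
\begin{equation}\label{gamma}
\operatorname{dist}(\Gamma_t,\A(\La_r))\le C(1+|t|)^Mr^{-N}.
\end{equation}
\end{lemma}

\begin{proof}
For all but finitely many $y$, the projection $Q_y=\theta_y(P^0_{|y|/2})$ fixes $\xi$.
For these $y$ put $F_y=h_yQ_y+Q_yh_y-Q_yh_yQ_y$, and for the others put $F_y=h_y$. Then
$F_y=F_y^*$ and $F_y\xi=h_y\xi$. By \eqref{vac}, $\|F_y\|=O(|y|^{-\infty})$, and it
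follows that $F=\sum_yF_y\in\A_\infty$.

Let $\delta$ be the generator of $\tau_t$ and let $\delta'=\delta-i[F,\cdot\,]$. For
local $A$ we have $\lan\xi,\delta'(A)\xi\ran=0$. By (D1), $\A_\infty$ is a core for
$\delta$. The local algebra is dense in $\A_\infty$, so it is a core for $\delta$ and
for $\delta'$. The state of $\xi$ is thus invariant under the dynamics generated by
$\delta'$. Let $H'$ be the corresponding GNS Hamiltonian. It satisfies $H'\xi=0$, and
the vectors $A\xi$ with local $A$ form a core for it.

The operator $H=H'+F$ is self-adjoint and implements $\tau_t$. On this core,
\[
HA\xi=\sum_y[h_y,A]\xi+AF\xi=\sum_yh_yA\xi .
\]
The symmetric operator $\sum_yh_y$ on $\mathcal D$ therefore has the closure $H$.

Finally, $e^{itH}e^{-itH'}=\Gamma_t$, where $\dot\Gamma_t=i\tau_t(F)\Gamma_t$ and
$\Gamma_0=1$. If we replace $\tau_t(F)$ by $\mathbb E_r\tau_t(F)$ in this equation, the
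solution is a unitary in $\A(\La_r)$. Duhamel's formula and (D1) then give
\eqref{gamma}.
\end{proof}

\section{Quantum double combinatorics}\label{a:double}

We prove Proposition~\ref{p:double}. The algebra $\DD$ commutes with $p_y$ for
$y\neq0$. Indeed, flatness of a face is gauge invariant, and a holonomy based at $0$ is
unchanged by gauge transformations at other vertices.

\emph{A basis.} Let $Q$ be a rectangle with lower left corner $o$, and let $x$ be a
vertex well inside $Q$. Let $P^Q_x$ be the product of the $\sA_y$ over interior
vertices $y\ne x$ and of the $\sB_y$ over faces $y\ne x$ of $Q$. Fix the values $b$ of
the boundary edges. The rectangle with the face $x$ removed retracts onto its boundary.
Hence the gauge transformations at the interior vertices act freely and transitively on
the configurations which extend $b$ and are flat away from the face $x$.

Let $\gamma\in G$ be the holonomy of the path which runs from $x$ straight left to the
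boundary and then down to $o$. Let $|b,\gamma\ran_x$ be the normalized uniform
superposition of the above configurations with given $b$ and $\gamma$. These vectors
form an orthonormal basis of the range of $P_x^Q$ in the Hilbert space of $Q$. If
$\beta$ is the counterclockwise boundary holonomy based at $o$, then
\begin{equation}\label{action}
\sA^g_x|b,\gamma\ran_x=|b,g\gamma\ran_x,\qquad
\sB^\varphi_x|b,\gamma\ran_x=\delta_{\varphi,\gamma\beta\gamma^{-1}}|b,\gamma\ran_x .
\end{equation}
In particular $\DD$ acts faithfully on the range of $P_0^Q$, so $P^a_r\ne0$.

\emph{Local topological order.} Let $A\in\A(\La_r)$ and let the vertex set of $Q$
contain $\La_{r+2}$. Then $A$ is diagonal in $b$ and commutes with the gauge
transformations at boundary vertices. So $\lan b,\gamma'|A|b,\gamma\ran_0$ depends only
on the orbit of $(b,\gamma,\gamma')$ under these transformations. The orbits are
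labelled by the pair $(\gamma\beta\gamma^{-1},\gamma'\gamma^{-1})$. By \eqref{action},
\begin{equation}\label{compress}
P^Q_0AP_0^Q\in\DD\,P_0^Q .
\end{equation}
Since $q^a$ is minimal, \eqref{ltqo} follows with $s=2$. For $a\ne a'$ we get
$q^aP_0^QAP_0^Qq^{a'}=0$, so $\pi_a$ and $\pi_{a'}$ are inequivalent. For large $Q$, the
projection of $A\xi_a$ onto the vectors without defects outside the origin is
$P^Q_0A\xi_a$. By \eqref{compress} these vectors therefore form the space $\DD\xi_a$.

\emph{Translations.} Define $u^Q_{x'x}=\sum_{b,\gamma}|b,\gamma\ran_{x'}\lan b,\gamma|_x$.
Then $u^Q_{x''x'}u^Q_{x'x}=u^Q_{x''x}$, and by \eqref{action} $u_{x'x}^Q$ intertwines
the actions of the Drinfeld doubles at $x$ and $x'$.

Let $Q'\supset Q$ be a larger rectangle with corner $o'$. A basis vector for $Q'$ is a
uniform superposition over flat configurations of the annulus between the two
boundaries. Each of these is tensored with a basis vector $|b,\gamma\ran_x$ for $Q$.
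Here $b$ is read off from the annulus, and $\gamma$ differs from the corresponding
holonomy for $Q'$ by the holonomy from $o$ left and then down to $o'$. None of these
data depend on $x$. Hence $u^Q_{x'x}P^{Q'}_x=u^{Q'}_{x'x}$.

It follows that $\xi_{a,x}:=u^Q_{x0}\xi_a$ does not depend on the large rectangle $Q$,
and that it is invariant under $q^a_x$ and all $p_y$, $y\ne x$. Thus
$U_a(x)A\xi_a:=\theta_x(A)\xi_{a,x}$ defines a unitary implementing $\theta_x$. The
group law follows from $u_{x+y,y}u_{y0}=u_{x+y,0}$. This proves (T2).

For a unit lattice vector $e$ put $u=u^Q_{e0}(1-p)$ and $v=u+u^*$. The sum in
Theorem~\ref{t:spec}(c) with $x=e$ then equals $\lan\eta',\eta\ran$.

\emph{Several anyons.} Write $q^{a_i}=\sB_0^{\varphi_i}f_i$. In a large rectangle,
choose a configuration whose face holonomies are $\varphi_i$ at $x_i$ and $1$
elsewhere. This can be done row by row. Apply $\theta_{x_i}(f_i)$ at each $x_i$ and
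$\sA_y$ at all other interior vertices. The result is non-zero, because the interior
gauge group acts freely. It satisfies the required constraints inside the rectangle. A
weak$^*$ limit point over growing rectangles is the desired state.\qed

\section{Mass shells at weak coupling}\label{a:spec}

The first lemma uses the filtering argument of Hastings \cite{Ha06}.

\begin{lemma}\label{l:filter}
Let $\tau'_t$ be the dynamics of $\sum_yh'_y$ with $h'$ local. Let $\alpha$ be an
automorphism commuting with translations, with $\alpha^{\pm1}$ continuous on
$\A_\infty$. Suppose that $\om_0\circ\alpha$ is a ground state for $\tau'$ whose GNS
Hamiltonian has the simple eigenvalue $0$ and a gap $\Delta>0$. Let $f$ be a real
Schwartz function with $\int f=1$ and $\operatorname{supp}\hat f\subset(-\Delta,\Delta)$.
Then $\tau_t=\alpha\tau'_t\alpha^{-1}$ satisfies {\rm(D1)} and {\rm(D2)} with
\[
h=\alpha(\bar h)-\om_0(\alpha(\bar h)),\qquad \bar h=\int dt\,f(t)\tau_t'(h').
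\]
\end{lemma}

\begin{proof}
The growth estimate in (D1) holds for $\tau'$ by the Lieb--Robinson bound
\cite{NSY19}, and it is preserved by conjugation with $\alpha$. The generator of
$\tau'$ commutes with $\tau'_t$, so $\sum_y[\bar h_y,A]=\sum_y[h'_y,A]$. By the choice
of $f$, the ground state vector is an eigenvector of $\bar h$. This gives (D2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:spec}]
(a) The unperturbed Hamiltonian is frustration free, its terms commute and have integer
spectrum, and it satisfies \eqref{ltqo}. For such Hamiltonians we use the following
stability theorem \cite{BHM10,BMNS12,NSY24}. For small $|\la|$ there is an automorphism
$\alpha_\la$, the spectral flow, such that $\om_0\circ\alpha_\la$ is a ground state of
$H(\la)$ whose GNS Hamiltonian has the simple eigenvalue $0$ and a gap of at least
$\frac12$. The spectral flow is the evolution over a time $\la$ under a translation
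invariant interaction which decays faster than any power, uniformly in the parameter.
Hence $\|\alpha_\la^{\pm1}(A)-A\|_N\le C|\la|\,\|A\|_M$ for suitable $C,M$
\cite{NSY19}. Lemma~\ref{l:filter} now gives (a).

(b) Since $h^0$ commutes with its translates,
\[
\tau_t^\la(h^0)-h^0=i\la\int_0^tdu\,\tau^\la_u\Big(\sum_y[v_y,h^0]\Big).
\]
So $h^1:=h-h^0$ satisfies $\|h^1\|_N=O(\la)$ for all $N$, and $h^1\xi_0=0$. Put
$R_r=P^0_{r-1}-P^0_r$ for integers $r\ge0$, with $P^0_{-1}=1$. By \eqref{vac}, $h^1$
annihilates $\lim_rP^0_r$, and
$\|R_rh^1R_{r'}\|\le C|\la|(1+r)^{-3}(1+r')^{-3}$. Also $R_r\le\sum_{|y|=r}h^0_y$. The
Cauchy--Schwarz inequality gives
\[
|\lan\phi,h^1\phi\ran|\le C|\la|\sum_r(1+r)^{-3}\|R_r\phi\|^2
\le C|\la|\sum_y(1+|y|)^{-3}\lan\phi,h^0_y\phi\ran .
\]
Let $H^0=\sum_yh^0_y$ in $\hil_a$. Summing over translates we obtain
\begin{equation}\label{rel}
|\lan\phi,(H_a-H^0)\phi\ran|\le C|\la|\,\lan\phi,H^0\phi\ran
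\end{equation}
on $\mathcal D$, which is a core for both operators.

The spectrum of $H^0$ lies in $\{1,2,\dots\}$. Its eigenprojection $E_0$ for the
eigenvalue $1$ has the range $\bigoplus_xU_a(x)\E_a\cong L^2(\T^2;\E_a)$. Let $E$ be the
spectral projection of $H_a$ for $[\frac12,\frac32]$. By \eqref{rel} and the Neumann
series for the resolvent,
\begin{equation}\label{close}
\|(H_a-1)E\|=O(\la),\qquad\|(H^0)^{1/2}(E-E_0)\|=O(\la).
\end{equation}
Thus $E$ maps $\operatorname{Ran}E_0$ isomorphically onto $\operatorname{Ran}E$, and
$E=\chi(H_a)$ for some $\chi\in C_0^\infty$.

By Lemma~\ref{l:cloud}, the matrix elements $\lan U_a(x)\eta',E\eta\ran$ and
$\lan U_a(x)\eta',H_aE\eta\ran$ decay rapidly in $x$ for $\eta,\eta'\in\E_a$. So
$X=E_0EE_0$ and $Y=E_0H_aEE_0$ act by smooth matrix functions of $\ka$. The unitary
$EX^{-1/2}$ identifies $H_aE$ with $m_a=X^{-1/2}YX^{-1/2}$. On the open dense set where
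the number of distinct eigenvalues of $m_a(\ka)$ is locally constant, these eigenvalues
are smooth and their graphs are isolated from each other. This proves (b).

(c) By \eqref{close}, $X=E_0+O(\la^2)$ and $m_a=E_0H_aE_0+O(\la^2)$. For $x\ne0$ we
have $h^0\eta=\eta$ and $h^0U_a(x)\eta'=0$. Hence
\[
\lan U_a(x)\eta',H_a\eta\ran=\Big\lan U_a(x)\eta',\sum_y[h_y,h^0]\eta\Big\ran .
\]
Write $\alpha_\la^{-1}(h^0)=h^0+Z$, where $\|Z\|_N=O(\la)$ for all $N$. Then
\[
\sum_y[h_y,h^0]=\alpha_\la\Big(\sum_y[h^0_y+\la v_y,h^0+Z]\Big)
=\la\sum_y[v_y,h^0]+\sum_y[h^0_y,Z]+O(\la^2).
\]
The commutator with $Z$ vanishes between two vectors in $\operatorname{Ran}E_0$. This
gives the formula in (c).

If the trace is non-zero, then $\operatorname{tr}m_a$ is a non-constant smooth periodic
function for small $\la\ne0$. Its Hessian is non-zero on an open set, so the same holds
for one of the mass shells.
\end{proof}

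\end{document}
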